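\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\at}{at}
\newcommand{\id}{\mathrm{id}}
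\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Db}{D^{\mathrm b}}

\title{Orlov's conjecture for products of two curves over $\Qb$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Orlov's conjecture asserts that the Rouquier dimension of a smooth
variety equals its dimension. We prove it for every product of two
smooth projective complex curves defined over $\Qb$. It follows for
abelian surfaces over $\Qb$, K3 surfaces of Picard number $20$,
Fermat surfaces, and blow-ups of the plane at any number of algebraic
points. The derived category of a curve over $\Qb$ is shown to be a
retract of that of a path algebra tensored with the path algebra of
$s\to t$. No other curve $C$ has this property: the diagonal dimension
of $C^n$ then attains the general upper bound $2n$.
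\end{abstract}

\maketitle

\section{Introduction and preliminaries}

For a smooth variety $X$, Orlov conjectures that all of $\Db(X)$ can
be built from one object using at most $\dim X$ cones
\cite[Conjecture~10]{Or1}. This way of measuring a triangulated
category goes back to Bondal and Van den Bergh \cite{BV} and to
Rouquier \cite{Ro}.

We work over $k=\C$. For an object $G$ of a triangulated category
$\mathcal C$, let $\langle G\rangle_1$ consist of the direct summands
of finite direct sums of shifts of $G$. Let $\langle G\rangle_{m+1}$
consist of the direct summands of extensions of an object of
$\langle G\rangle_1$ by an object of $\langle G\rangle_m$. The
Rouquier dimension is
\[
 \Rdim\mathcal C=\min\{d:\mathcal C=\langle G\rangle_{d+1}
 \text{ for some }G\}.
\]
We write $\Rdim X$ for $\Rdim\Db(X)$.

\begin{conjecture}[Orlov {\cite[Conjecture~10]{Or1}}]\label{conj:orlov}
Every smooth quasi-projective variety $X$ satisfies $\Rdim X=\dim X$.
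\end{conjecture}

Rouquier treated smooth affine varieties, projective spaces and
quadrics \cite{Ro}, Orlov treated curves \cite{Or1}, and Olander
treated quasi-affine varieties \cite{Ol1}. Tilting objects give the
conjecture for del Pezzo surfaces \cite{BF}. It also holds for toric
varieties \cite{FH,HHL}, for some varieties with a known mirror
\cite{BC}, and for the plane blown up in at most nine points
\cite{Pi}. The work closest to ours is that of Ballard, Favero and
Katzarkov \cite{BFK}. They proved the conjecture for certain weighted
Fermat hypersurfaces and certain products of these, by comparing them
with tensor products of Dynkin quivers. To our knowledge, the
conjecture was open for products of two curves and for abelian
surfaces, apart from special cases.

A related invariant is the diagonal dimension of a smooth projective
variety $X$ \cite{BF,EL}:
\[
 \Ddim X=\min\{d:\OO_\Delta\in\langle G\boxtimes G'\rangle_{d+1}
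 \text{ for some }G,G'\in\Db(X)\}.
\]
By \cite[Theorem~7.17 and the proof of Proposition~7.9]{Ro},
\begin{equation}\label{eq:bounds}
 \dim X\leq\Rdim X\leq\Ddim X\leq2\dim X.
\end{equation}
Olander showed that the last bound is attained by curves of positive
genus \cite{Ol2}. We know of no earlier example attaining it in higher
dimension.

We work with the class of algebras $B\otimes_k k(s\to t)$,
also used by Yan and Zhu to disprove the TF-cone conjecture \cite{YZ}.
A module over such an algebra is a morphism of $B$-modules, and their
argument separates what can be read from the two components from what
depends on the connecting morphism. Our argument makes a similar
separation, although no result of \cite{YZ} is needed. For $r\geq7$,
consider the quiver
\[
 \begin{tikzcd}
  (1,s)\arrow[r]\arrow[d] & (2,s)\arrow[r]\arrow[d]
   & \cdots\arrow[r] & (r-1,s)\arrow[d]\\
  (1,t)\arrow[r] & (2,t)\arrow[r] & \cdots\arrow[r] & (r-1,t)
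 \end{tikzcd}
\]
with all squares commuting. Its algebra is
\[
 A_r=B_r\otimes_k k(s\to t),\qquad B_r=k(1\to2\to\cdots\to r-1).
\]
Using Belyi's theorem, we show that the derived category of any curve
over $\Qb$ is a retract of some $\Db(A_r)$, in the sense of
Subsection~\ref{sec:retracts}. For a product of two curves, the two
connecting morphisms form a commutative square, whose derived category
has only finitely many indecomposable objects up to shift. Each of
the two remaining factors costs one cone. This gives the following
theorem, in which all curves are smooth, projective and connected.

\begin{maintheorem}\label{thm:surfaces}
One has $\Rdim S=2$ and $\Ddim S\leq3$ for each of the following
smooth projective surfaces $S$:
\begin{enumerate}
\item[(a)] a product $C_1\times C_2$ of curves defined over $\Qb$, its
blow-up at a finite set of $\Qb$-points, or any surface onto which
such a blow-up maps;
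\item[(b)] an abelian surface defined over $\Qb$, or its Kummer surface;
\item[(c)] a K3 surface of Picard number $20$;
\item[(d)] a Fermat surface of any degree;
\item[(e)] the blow-up of $\PP^2$ at a finite set of $\Qb$-points.
\end{enumerate}
In particular, Conjecture~\ref{conj:orlov} holds for these surfaces.
\end{maintheorem}

The second theorem shows that the field of definition really affects
the diagonal dimension, and that the last bound in \eqref{eq:bounds}
is sharp in every dimension.

\begin{maintheorem}\label{thm:curves}
Let $X=C_1\times\cdots\times C_n$ be a product of $n\geq1$ curves.
\begin{enumerate}
\item[(a)] If every $C_i$ is defined over $\Qb$, then
\[
 \Rdim X\leq\lceil 3n/2\rceil-1,\qquad \Ddim X\leq\lceil 3n/2\rceil.
\]
The same bounds hold for every abelian variety of dimension $n$
defined over $\Qb$.
\item[(b)] If no $C_i$ is defined over $\Qb$, then $\Ddim X=2n$.
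\item[(c)] For a curve $C$, the following are equivalent:
\begin{enumerate}
\item[(i)] $C$ is defined over $\Qb$;
\item[(ii)] $\Db(C)$ is a retract of $\Db(B\otimes_k k(s\to t))$ for
the path algebra $B$ of some finite acyclic quiver;
\item[(iii)] $\Ddim(C\times C)\leq3$.
\end{enumerate}
\end{enumerate}
\end{maintheorem}

We do not settle Conjecture~\ref{conj:orlov} in general. Our proof of
$\Rdim S=2$ always gives $\Ddim S\leq3$ as well, so
Theorem~\ref{thm:curves}(b) shows that it cannot be extended to a
product of two curves neither of which is defined over $\Qb$.

The argument is arranged as follows. Section~\ref{sec:tensor} bounds
both dimensions for tensor products of path algebras.
Section~\ref{sec:belyi} passes from a curve over $\Qb$ to an algebra
$A_r$. Section~\ref{sec:rouquier} combines these steps to prove
Theorem~\ref{thm:curves}(a) and Theorem~\ref{thm:surfaces}.
Section~\ref{sec:diagonal} derives lower bounds from derivations of
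$\C$ and finishes the proof of Theorem~\ref{thm:curves}.
We first fix the framework.

\subsection{Functors and diagonal dimension}

Three kinds of categories occur: $\Db(X)$ for a connected smooth
projective variety $X$, the equivariant category $\Db_\Gamma(X)$ for
a finite group $\Gamma$ acting on $X$, and the category $\Db(\Lambda)$
of right modules over a finite-dimensional algebra of finite global
dimension. With their usual enhancements, these are smooth and proper
dg categories.

A functor always means a dg functor in the sense of derived Morita
theory \cite{To,TV}. The functors from $\mathcal C$ to $\mathcal D$
form a triangulated category $\Fun(\mathcal C,\mathcal D)$, and each of
them has both adjoints. For varieties they are given by Fourier--Mukai
kernels, and for algebras by complexes of bimodules. Tensor products
satisfy
\[
 \Db(X)\otimes\Db(Y)\simeq\Db(X\times Y),\qquad
 \Db(\Lambda)\otimes\Db(\Lambda')\simeq\Db(\Lambda\otimes_k\Lambda').
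\]

For $G,G'\in\mathcal C$, put $F_{G,G'}=\RHom(G,-)\otimes_kG'$. Define
$\Ddim\mathcal C$ as the least $d$ such that
\[
 \id_{\mathcal C}\in\langle F_{G,G'}\rangle_{d+1}
 \quad\text{in }\Fun(\mathcal C,\mathcal C)
\]
for some $G,G'$. On a variety, $F_{G,G'}$ has kernel
$G^\vee\boxtimes G'$, so this agrees with the earlier definition.
On an algebra, $F_{\Lambda,\Lambda}$ is given by the free bimodule
$\Lambda\otimes_k\Lambda$.

\subsection{Retracts}\label{sec:retracts}

We call $\mathcal C$ a retract of $\mathcal D$, and write
$\mathcal C\preceq\mathcal D$, if there are functors
$\Phi\colon\mathcal C\to\mathcal D$ and
$\Psi\colon\mathcal D\to\mathcal C$ such that $\id_{\mathcal C}$ is a
direct summand of $\Psi\Phi$ in $\Fun(\mathcal C,\mathcal C)$.
The next two lemmas collect standard arguments; compare \cite{Ro,BFK}.

\begin{lemma}\label{lem:retract}
The relation $\preceq$ is transitive and compatible with tensor
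products. If $\mathcal C\preceq\mathcal D$, then
\[
 \Rdim\mathcal C\leq\Rdim\mathcal D,\qquad
 \Ddim\mathcal C\leq\Ddim\mathcal D.
\]
\end{lemma}

\begin{proof}
Composition and tensor product of functors are additive in each
variable, which gives the first assertion.

Let $\Phi,\Psi$ be as in the definition. If
$\mathcal D=\langle G\rangle_{d+1}$, then each $E\in\mathcal C$ is a
summand of $\Psi\Phi E\in\langle\Psi G\rangle_{d+1}$. This proves the
first inequality.

Let $\Phi^L$ be left adjoint to $\Phi$. The exact functor
$F\mapsto\Psi F\Phi$ takes $F_{G,G'}$ to $F_{\Phi^LG,\Psi G'}$. It
takes $\id_{\mathcal D}$ to $\Psi\Phi$, which has $\id_{\mathcal C}$ as
a summand. This proves the second inequality.
\end{proof}

\begin{lemma}\label{lem:examples}
\leavevmode
\begin{enumerate}
\item[(a)] If $f\colon Y\to X$ is a surjective morphism of smooth
projective varieties of the same dimension, then $\Db(X)\preceq\Db(Y)$.
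\item[(b)] If a finite group $\Gamma$ acts on $X$, then
$\Db(X)\preceq\Db_\Gamma(X)\preceq\Db(X)$.
\item[(c)] Let $T\in\mathcal D$ satisfy $\Hom(T,T[j])=0$ for $j\neq0$,
and suppose that $\Lambda=\End(T)$ has finite global dimension. Then
$\Db(\Lambda)\preceq\mathcal D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functor $Rf_*Lf^*$ has kernel $\Delta_*Rf_*\OO_Y$. The Jacobian
of $f$ is a section of $f^!\OO_X=\omega_Y\otimes f^*\omega_X^{-1}$.
Together with the duality trace it gives
\[
 \OO_X\longrightarrow Rf_*\OO_Y\longrightarrow Rf_*f^!\OO_X
 \longrightarrow\OO_X.
\]
The composite is a scalar. Over the open set where $f$ is finite and
\'etale, it is $\deg f\neq0$. Hence $\OO_X$ is a summand of $Rf_*\OO_Y$.

(b) Induction followed by the forgetful functor is
$\bigoplus_{g\in\Gamma}g^*$. The composite in the other order is the
tensor product with the regular representation. In characteristic
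zero, both have the identity as a summand.

(c) The dg algebra $\RHom(T,T)$ is quasi-isomorphic to $\Lambda$. Thus
$-\otimes^{\mathbf L}_\Lambda T$ is a fully faithful functor
$\Db(\Lambda)\to\mathcal D$. Its composite with the right adjoint
$\RHom(T,-)$ is the identity.
\end{proof}

\section{Tensor products of path algebras}\label{sec:tensor}

We bound the two dimensions for a tensor product of algebras of the
form $B\otimes_k k(s\to t)$. Both the saving of one cone from a Dynkin
factor and the merging of two small factors come from \cite{BFK};
we include the proofs.

\begin{proposition}\label{prop:tensor}
Let $H_1,\ldots,H_m$ be path algebras of finite acyclic quivers, where
$m\geq1$, and put $\Lambda=H_1\otimes_k\cdots\otimes_kH_m$. Then
$\Ddim\Db(\Lambda)\leq m$. If $H_m$ is of Dynkin type, then
$\Rdim\Db(\Lambda)\leq m-1$.
\end{proposition}

\begin{proof}
A path algebra has a projective bimodule resolution of length at most
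one, with terms indexed by its vertices and its arrows. The tensor
product of these resolutions is a projective bimodule resolution of
$\Lambda$ of length at most $m$. Hence
$\Lambda\in\langle\Lambda\otimes_k\Lambda\rangle_{m+1}$, which is the
first assertion.

Write $\Lambda=\Lambda'\otimes_kH_m$. The same construction gives an
exact sequence
\[
 0\longrightarrow R_{m-1}\longrightarrow\cdots\longrightarrow R_0
 \longrightarrow\Lambda'\longrightarrow0,
\]
where each $R_j$ is a finite sum of bimodules
$\Lambda'e\otimes_ke'\Lambda'$ for idempotents $e,e'\in\Lambda'$.
It splits as a sequence of left modules. For a bounded complex $E$ of
finite-dimensional $\Lambda$-modules, applying $E\otimes_{\Lambda'}-$
therefore gives an exact sequence of complexes of $\Lambda$-modules
\[
 0\longrightarrow E_{m-1}\longrightarrow\cdots\longrightarrow E_0
 \longrightarrow E\longrightarrow0.
\]
Each $E_j$ is a finite sum of complexes $e'\Lambda'\otimes_kEe$, where
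the component $Ee$ is a complex of $H_m$-modules.

By Gabriel's theorem, $H_m$ has finitely many indecomposable modules;
let $M$ be their direct sum. Since $H_m$ is hereditary,
$\Db(H_m)=\langle M\rangle_1$. It follows that
$E_j\in\langle\Lambda'\otimes_kM\rangle_1$ for all $j$, and so
$E\in\langle\Lambda'\otimes_kM\rangle_m$.
\end{proof}

\begin{lemma}\label{lem:square}
The algebra $k(s\to t)\otimes_kk(s\to t)$ is derived equivalent to a
path algebra of type $D_4$.
\end{lemma}

\begin{proof}
This is the algebra of a commutative square. Number its indecomposable
projective modules so that $P_1$ has length four and $P_4$ is simple.
With $N=\rad P_1$, there is an exact sequence
\[
 0\longrightarrow P_4\longrightarrow P_2\oplus P_3
 \longrightarrow N\longrightarrow0.
\]
Put $U=P_1\oplus P_2\oplus P_3\oplus N$. The map
$\Hom(P_2\oplus P_3,U)\to\Hom(P_4,U)$ is surjective, so
$\Ext^1(U,U)=0$. The sequence also shows that $U$ has projective
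dimension one and generates the derived category. Thus $U$ is a
tilting module.

All four summands of $U$ have endomorphism algebra $k$. Up to scalars,
the nonzero maps between distinct summands are the inclusions
$P_2\subset N$, $P_3\subset N$ and $N\subset P_1$, and their two
composites. Hence $\End(U)$ is a path algebra of type $D_4$.
\end{proof}

\begin{corollary}\label{cor:tensor}
Let $H_1,\ldots,H_n$ be path algebras of finite acyclic quivers, where
$n\geq1$, and put
\[
 \Lambda=\bigotimes_{i=1}^n\bigl(H_i\otimes_kk(s\to t)\bigr).
\]
Then $\Rdim\Db(\Lambda)\leq\lceil3n/2\rceil-1$ and
$\Ddim\Db(\Lambda)\leq\lceil3n/2\rceil$.
\end{corollary}

\begin{proof}
Group the $n$ factors $k(s\to t)$ in pairs, leaving one over if $n$ is
odd. By Lemma~\ref{lem:square}, $\Lambda$ is derived equivalent to a
tensor product of $n+\lceil n/2\rceil=\lceil3n/2\rceil$ path algebras,
at least one of which is of Dynkin type. Now apply
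Proposition~\ref{prop:tensor}.
\end{proof}

\section{Belyi maps and morphism categories}\label{sec:belyi}

We show that the derived category of every curve over $\Qb$ is a
retract of some $\Db(A_r)$. The link between the two is the weighted
projective line of type $(2,3,r)$.

\subsection{A Galois cover with three branch points}

\begin{lemma}\label{lem:belyi}
Let $C$ be a curve defined over $\Qb$. There are a finite surjective
morphism of curves $C'\to C$ and a finite group $\Gamma$ acting
faithfully on $C'$ with the following properties. The quotient
$C'/\Gamma$ is $\PP^1$, and the quotient map has exactly three branch
points, with ramification indices $2$, $3$ and $r$ for some $r\geq8$.
\end{lemma}

\begin{proof}
Belyi's theorem \cite{Be} gives a nonconstant map
$\beta\colon C\to\PP^1$ that is unramified outside $\{0,1,\infty\}$.
The map $\beta^4$ has the same property, so we may assume that the
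order of every pole of $\beta$ is divisible by four. Consider the
rational function
\[
 j(\lambda)=\frac{4(\lambda^2-\lambda+1)^3}{27\lambda^2(\lambda-1)^2},
 \qquad
 j(\lambda)-1=
 \frac{(\lambda+1)^2(\lambda-2)^2(2\lambda-1)^2}
      {27\lambda^2(\lambda-1)^2}.
\]
It has degree six. All its ramification indices over $0$ are $3$, and
all those over $1$ and $\infty$ are $2$. By the Riemann--Hurwitz
formula, it has no other ramification. Its fibre over $\infty$ is
$\{0,1,\infty\}$.

Thus $j\circ\beta$ is unramified outside $\{0,1,\infty\}$. Its
ramification indices are all $3$ over $0$ and all $2$ over $1$, and at
least one index over $\infty$ is divisible by eight.

Let $C'\to\PP^1$ be the Galois closure of $j\circ\beta$, with group
$\Gamma$. Its ramification index over a point is the least common
multiple of the indices of $j\circ\beta$ over that point. This gives
the assertion.
\end{proof}

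\subsection{The weighted projective line}

Let $\mathbb L$ be the abelian group with generators
$\vec x,\vec y,\vec z$ and relations $2\vec x=3\vec y=r\vec z$. It grades
the ring
\[
 R=k[x,y,z]/(x^2+y^3+z^r).
\]
The category $\coh\mathbb X_r$ of coherent sheaves on the weighted
projective line of type $(2,3,r)$ is the quotient of the category of
finitely generated $\mathbb L$-graded $R$-modules by those of finite
length. Equivalently, $\mathbb X_r$ is the root stack of $\PP^1$ with
three points of orders $2$, $3$ and $r$. Let
$D^{\mathbb L}_{\mathrm{sg}}(R)$ be the graded singularity category.
We use three known results.
\begin{enumerate}
\item[(F1)] The category $\coh\mathbb X_r$ has a tilting bundle $T$.
Its endomorphism algebra $K_r$ is a canonical algebra and has finite
global dimension \cite{GL}.
\item[(F2)] If $r\geq7$, that is, if $\frac12+\frac13+\frac1r<1$, there
is a fully faithful exact functor
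$\Db(\coh\mathbb X_r)\to D^{\mathbb L}_{\mathrm{sg}}(R)$. This is
Orlov's theorem \cite[Theorem~2.5]{Or2} in its $\mathbb L$-graded form;
see \cite{KLM,BFK}.
\item[(F3)] There is an exact equivalence
$D^{\mathbb L}_{\mathrm{sg}}(R)\simeq\Db(A_r)$ \cite{FU,KLM}. For weights
$(a,b,c)$, the algebra in these references is the tensor product of
the path algebras of linearly oriented quivers with $a-1$, $b-1$ and
$c-1$ vertices. For $(2,3,r)$ this is $A_r$.
\end{enumerate}

\begin{proposition}\label{prop:curve}
For every curve $C$ defined over $\Qb$, there is an integer $r\geq8$
such that
\[
 \Db(C)\preceq\Db(A_r).
\]
\end{proposition}

\begin{proof}
Choose $C'$, $\Gamma$ and $r$ as in Lemma~\ref{lem:belyi}. The stack
$[C'/\Gamma]$ is a smooth curve with trivial generic stabilizer and
coarse space $\PP^1$. It has three points with nontrivial stabilizer,
of orders $2$, $3$ and $r$. It is therefore isomorphic to
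$\mathbb X_r$. Lemma~\ref{lem:examples}(a), (b) and (F1) give
\[
 \Db(C)\preceq\Db(C')\preceq\Db_\Gamma(C')\simeq\Db(K_r).
\]
By (F2) and (F3), the tilting bundle $T$ has an image
$T'\in\Db(A_r)$ with $\End(T')\cong K_r$ and $\Hom(T',T'[j])=0$ for
$j\neq0$. Hence $\Db(K_r)\preceq\Db(A_r)$ by
Lemma~\ref{lem:examples}(c). Only the object $T'$ is used here, so the
functors in (F2) and (F3) need not be lifted to dg functors.
\end{proof}

\section{The Rouquier dimension}\label{sec:rouquier}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(a)]
Proposition~\ref{prop:curve} and Lemma~\ref{lem:retract} give
\[
 \Db(C_1\times\cdots\times C_n)\preceq
 \Db(A_{r_1}\otimes_k\cdots\otimes_kA_{r_n})
\]
for suitable $r_1,\ldots,r_n$. The bounds follow from
Corollary~\ref{cor:tensor}.

Let $V$ be an abelian variety of dimension $n$ over $\Qb$. Choose $n$
irreducible closed subvarieties of dimension one, defined over $\Qb$
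and smooth at the origin, whose tangent lines there span $T_0V$.
Let $C_1,\ldots,C_n$ be their normalizations. The addition map
$C_1\times\cdots\times C_n\to V$ is \'etale at a point over the origin,
and hence is surjective. Lemma~\ref{lem:examples}(a) transfers the
bounds to $V$.
\end{proof}

To reach the other surfaces we use the McKay correspondence.

\begin{lemma}\label{lem:involution}
Let $\iota$ be an involution of a smooth projective surface $Y$ with
finitely many fixed points, and let $\widetilde Y$ be the minimal
resolution of $Y/\langle\iota\rangle$. Then
$\Db(\widetilde Y)\preceq\Db(Y)$.
\end{lemma}

\begin{proof}
At each fixed point, $\iota$ acts on the tangent plane by $-1$, which
has determinant one. By \cite[Theorem~1.2]{BKR}, there is a
Fourier--Mukai equivalence
$\Db(\widetilde Y)\simeq\Db_{\langle\iota\rangle}(Y)$.
Apply Lemma~\ref{lem:examples}(b).
\end{proof}

\begin{lemma}\label{lem:blowup}
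Let $C_1,C_2$ be curves over $\Qb$, and let $Z\subset C_1\times C_2$ be
a nonempty finite set of $\Qb$-points. There are curves $C_1',C_2'$
over $\Qb$ such that
\[
 \Db\bigl(\Bl_Z(C_1\times C_2)\bigr)\preceq\Db(C_1'\times C_2').
\]
\end{lemma}

\begin{proof}
Choose a rational function on $C_i$, defined over $\Qb$, with a simple
zero at every point of the image of $Z$. Adjoining its square root
gives a double cover $C_i'\to C_i$ branched at these points, and
possibly at others. Let $\iota$ be the product of the two covering
involutions on $Y=C_1'\times C_2'$. Its fixed set is finite. If $Y'$ is
the blow-up of $Y$ at this set, then
$\widetilde Y=Y'/\langle\iota\rangle$ is the minimal resolution of
$Y/\langle\iota\rangle$.

Each point of $Z$ has a single preimage in $Y$, and this preimage is
fixed by $\iota$. In local analytic coordinates $x,y$ there, the ideal
of $Z$ pulls back to $(x^2,y^2)$. This ideal becomes invertible on
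$Y'$. We obtain a surjective morphism $Y'\to\Bl_Z(C_1\times C_2)$. It
is invariant under $\iota$, so it factors through $\widetilde Y$.
Lemmas~\ref{lem:examples}(a) and~\ref{lem:involution} now give
\[
 \Db\bigl(\Bl_Z(C_1\times C_2)\bigr)\preceq\Db(\widetilde Y)
 \preceq\Db(Y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
By \eqref{eq:bounds}, it suffices to prove that $\Rdim S\leq2$ and
$\Ddim S\leq3$. These inequalities pass to retracts. By
Theorem~\ref{thm:curves}(a) with $n=2$, they hold for products of two
curves over $\Qb$ and for abelian surfaces over $\Qb$.

Case (a) follows from Lemmas~\ref{lem:blowup}
and~\ref{lem:examples}(a). The Kummer surfaces in (b) are covered by
Lemma~\ref{lem:involution}, with $\iota=-1$.

For (c), we use the results of Shioda and Inose \cite{SI} and of Shioda
\cite{Sh}. They provide elliptic curves $E_1,E_2$ with complex
multiplication and a dominant rational map of degree two
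\[
 \Km(E_1\times E_2)\dashrightarrow S.
\]
Both curves are defined over $\Qb$. The covering involution is an
automorphism, because a K3 surface is minimal. It fixes the pullback
of a nonzero holomorphic two-form on $S$, so it is symplectic and has
finitely many fixed points. The minimal resolution of the quotient is
a K3 surface birational to $S$, and hence isomorphic to $S$. Thus (c)
follows from (b) and Lemma~\ref{lem:involution}.

For (d), write the surface as $x_0^d+x_1^d=x_2^d+x_3^d$, and let $F$ be
the curve $u_0^d+u_1^d=u_2^d$. Following \cite{SK}, consider the
dominant rational map
\[
 F\times F\dashrightarrow S,\qquad
 (u,v)\longmapsto[u_0v_2:u_1v_2:u_2v_0:u_2v_1].
\]
Since $u_0$ and $u_1$ have no common zero on $F$, its base ideal is
$(u_2,v_2)$. This is the ideal of a reduced set of $d^2$ algebraic
points. The blow-up at that set maps onto $S$, so (a) applies.

For (e), let $Z\subset\PP^2$ be the given set. Choose distinct
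$\Qb$-points $p,q$ such that the line through them misses $Z$.
Contracting the strict transform of this line identifies
$\Bl_{Z\cup\{p,q\}}\PP^2$ with the blow-up of $\PP^1\times\PP^1$ at
$|Z|+1$ distinct $\Qb$-points. This surface maps onto $\Bl_Z\PP^2$,
and (a) applies again.
\end{proof}

\section{Derivations and the diagonal dimension}\label{sec:diagonal}

Let $X$ be a smooth projective variety of dimension $n\geq1$, and let
$\partial$ be a derivation of the field $\C$. Base change along
\[
 \C\longrightarrow\C[\epsilon]=\C[z]/(z^2),\qquad
 a\longmapsto a+\epsilon\,\partial a,
\]
gives a first-order deformation $X_\partial$ of $X$. Let
$\kappa(\partial)\in H^1(X,T_X)$ be its Kodaira--Spencer class; such
classes are classical, see \cite{Bu}. The projection
$\rho\colon X_\partial\to X$ is a morphism of schemes that restricts to
the identity on the closed fibre. In general it is not a morphism
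over $\C$.

A cone of a map between external products extends over this
deformation, even when the diagonal does not. Each factor
$\kappa(\partial)$ in a nonzero product therefore accounts for two
cones.

\begin{proposition}\label{prop:lower}
If $\kappa(\partial)^n\neq0$ in $H^n(X,\bigwedge^nT_X)$ for some
derivation $\partial$ of $\C$, then $\Ddim X=2n$.
\end{proposition}

\begin{proof}
Put $Y=X\times X$ and $\mathcal Y=X_\partial\times_\C X$, where
$X_\partial$ is a $\C$-scheme through the inclusion
$\C\subset\C[\epsilon]$. Then $\mathcal Y$ is a first-order deformation
of $Y$ with class $\kappa_Y=\mathrm{pr}_1^*\kappa(\partial)\in H^1(Y,T_Y)$.
For $E\in\Db(Y)$, the product of the Atiyah class with $\kappa_Y$ is a
morphism
\[
 \varpi_E\colon E\xrightarrow{\ \at_E\ }E\otimes\Omega_Y[1]
 \xrightarrow{\ \kappa_Y\ }E[2].
\]
It is natural in $E$ and compatible with shifts. It vanishes whenever
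$E$ is the derived restriction of a perfect complex on $\mathcal Y$
\cite{HT}. We write $\varpi_E^m\colon E\to E[2m]$ for its iterates.

Fix $G,G'\in\Db(X)$, and let $\mathcal S$ be the class of finite direct
sums of shifts of $G\boxtimes G'$. The object $G\boxtimes G'$ is the
restriction of $L\rho^*G\boxtimes G'$. By the K\"unneth formula, a
morphism $G\boxtimes G'\to(G\boxtimes G')[l]$ is a finite sum
$\sum_i a_i\boxtimes b_i$ with $a_i\in\Ext^*(G,G)$ and
$b_i\in\Ext^*(G',G')$. It is the restriction of
$\sum_i L\rho^*a_i\boxtimes b_i$. Consequently, every morphism between
objects of $\mathcal S$ extends to $\mathcal Y$, and so does its cone.
This proves that
\begin{equation}\label{eq:two-layers}
 \varpi_E=0\quad\text{for every extension $E$ of two objects of }
 \mathcal S.
\end{equation}

Next, suppose that $E'\to E\to E''$ is an exact triangle with
$\varpi_{E'}^a=0$ and $\varpi_{E''}^b=0$. By naturality, $\varpi_E^b$
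factors through $E'[2b]$. A second use of naturality gives
$\varpi_E^{a+b}=0$.

Every object of $\langle G\boxtimes G'\rangle_{2n}$ is a summand of an
iterated extension of $2n$ objects of $\mathcal S$
\cite[Section~2.2]{BV}. By the octahedral axiom, these can be grouped
into $n$ objects as in \eqref{eq:two-layers}. Hence
\begin{equation}\label{eq:vanishing}
 \varpi_E^n=0\qquad\text{for all }E\in\langle G\boxtimes G'\rangle_{2n}.
\end{equation}

It remains to compute this class on the diagonal. Put
$\mathcal R=R\mathcal Hom(\OO_\Delta,\OO_\Delta)$. Its cohomology
sheaves are $\mathcal H^q(\mathcal R)=\Delta_*\bigwedge^qT_X$ for
$0\leq q\leq n$, and composition induces the exterior product. The
Atiyah class of $\OO_\Delta$ is a morphism
$\alpha\colon T_Y[-1]\to\mathcal R$, and
$\varpi_{\OO_\Delta}=\alpha_*\kappa_Y$.

Locally, $\OO_\Delta$ is resolved by the Koszul complex on functions
$x_i-y_i$. The value of $\alpha$ on a vector field is represented by
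the derivative of the Koszul differential along that field. Thus, up
to sign, $\mathcal H^1(\alpha)$ is the projection of $T_Y$ onto the
normal bundle $\Delta_*T_X$. It takes $\kappa_Y$ to
$\pm\kappa(\partial)$.

Since $\mathcal H^n(\mathcal R)$ is the highest cohomology sheaf, we
can form the composite
\[
 T_Y^{\otimes n}[-n]\xrightarrow{\ \alpha^{\otimes n}\ }
 \mathcal R^{\otimes n}\longrightarrow\mathcal R
 \longrightarrow\Delta_*{\textstyle\bigwedge^n}T_X[-n].
\]
Its source and target are sheaves placed in the same degree, so it is
determined by its effect on $\mathcal H^n$. Up to sign, it is therefore
the projection to the normal bundle followed by the exterior product.

Apply this composite to $\kappa_Y^{\otimes n}\in H^n(Y,T_Y^{\otimes n})$.
The first two arrows give $\pm\varpi_{\OO_\Delta}^n$, and all three give
$\pm\kappa(\partial)^n\neq0$. By \eqref{eq:vanishing}, $\OO_\Delta$
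does not lie in $\langle G\boxtimes G'\rangle_{2n}$. As $G$ and $G'$
were arbitrary, $\Ddim X\geq2n$. The opposite inequality is part of
\eqref{eq:bounds}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(b) and (c)]
Suppose that no $C_i$ is defined over $\Qb$. Each $C_i$ then has
positive genus. Its point in the coarse moduli space, which is the
$j$-line in genus one, is not a $\Qb$-point. Hence some regular function
on an affine neighbourhood of that point, with both defined over
$\Qb$, takes a transcendental value $u_i$ there.

The derivations of $\C$ that kill $u_i$ form a proper subspace of the
complex vector space of all derivations. We can therefore choose
$\partial$ with $\partial u_i\neq0$ for every $i$. On the family
$(C_i)_\partial$, the chosen function has the value
$u_i+\epsilon\,\partial u_i$. This deformation is thus nontrivial, and
its class $\kappa_i\in H^1(C_i,T_{C_i})$ is nonzero.

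The class of $X_\partial$ is
$\kappa(\partial)=\sum_i\mathrm{pr}_i^*\kappa_i$. The summands have
bidegree $(1,1)$ in $H^*(X,\bigwedge^*T_X)$, so they commute, and each
has square zero. By the K\"unneth formula,
\[
 \kappa(\partial)^n=\pm\,n!\;\kappa_1\boxtimes\cdots\boxtimes\kappa_n\neq0.
\]
Proposition~\ref{prop:lower} gives (b).

In (c), Proposition~\ref{prop:curve} shows that (i) implies (ii).
Lemma~\ref{lem:retract} and Corollary~\ref{cor:tensor}, with $n=2$,
show that (ii) implies (iii). Finally, (iii) implies (i) by part (b).
\end{proof}

The same criterion separates a very general K3 surface from those in
Theorem~\ref{thm:surfaces}.

\begin{corollary}
A very general polarized K3 surface of any given degree has diagonal
dimension $4$.
\end{corollary}

\begin{proof}
Take a family of polarized K3 surfaces of this degree over a smooth
irreducible base $U$, defined over $\Qb$, whose Kodaira--Spencer maps
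are onto the spaces of polarized first-order deformations. A very
general surface $X$ is the fibre over a complex point lying over the
generic point of $U$. This point is an embedding $\Qb(U)\subset\C$.

A tangent vector at that point is a derivation $\Qb(U)\to\C$. It
extends to a derivation $\partial$ of $\C$, and $X_\partial$ is the
deformation in the given direction. Under the isomorphism
$T_X\cong\Omega_X$, the classes $\kappa(\partial)$ therefore fill the
primitive part of $H^{1,1}(X)$. Up to a nonzero constant, the square
$\kappa(\partial)^2$ is the self-intersection number. The intersection
form is nondegenerate on the primitive part, so
$\kappa(\partial)^2\neq0$ for some $\partial$, and
Proposition~\ref{prop:lower} applies.
\end{proof}

\end{document}
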